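\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sh}{sh}

\begin{document}

\title[On the $\Sigma$-invariants of normal subgroups]{On the Bieri-Neumann-Strebel-Renz $\Sigma$-invariants of normal subgroups with non-abelian quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a normal subgroup of a group $H$ of type $FP_n$. We extend two criteria from abelian to nilpotent quotients $H/K$. First, $K$ has type $FP_n$ if and only if $\Sigma^n(H,\Z)$ contains all characters that vanish on $K$. Second, in that case an $H$-invariant character of $K$ lies in $\Sigma^n(K,\Z)$ if and only if all its extensions lie in $\Sigma^n(H,\Z)$. Both criteria have homotopical versions. We then characterize all finitely generated quotients for which the second criterion is valid by a maximum principle, which we make explicit for linear groups. As an application, every term of the Johnson filtration is finitely generated in genus at least $4$.
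\end{abstract}

\maketitle

\section{Introduction}

A group has type $F_n$, in the sense of Wall \cite{Wall}, when it has a classifying space with finitely many cells in dimensions at most $n$. It has type $FP_n$, in the sense of Bieri \cite{Bieri}, when the trivial module $\Z$ has a projective resolution that is finitely generated in these dimensions. Neither property passes to normal subgroups in general.

The $\Sigma$-invariants decide when they do, provided that the quotient is abelian. They originate in the work of Bieri and Strebel on metabelian groups \cite{BS}. The invariant $\Sigma^1(H)$ is due to Bieri, Neumann and Strebel \cite{BNS}, and the higher invariants $\Sigma^n(H,\Z)$ and $\Sigma^n(H)$ to Bieri and Renz \cite{BR} and to Renz \cite{Renz}. For $H$ of type $FP_n$ and $[H,H]\subseteq K\subseteq H$, the Bieri-Renz theorem says that $K$ has type $FP_n$ exactly when $\Sigma^n(H,\Z)$ contains the sphere $S(H,K)$ of characters vanishing on $K$. Kochloukova and Mendon\c{c}a \cite[Thm.~1.1]{KM} proved a companion result: if $K$ also has type $FP_n$ and $\chi$ is a character of $K$ with $\chi([H,H])=0$, then $[\chi]\in\Sigma^n(K,\Z)$ exactly when all extensions of $\chi$ lie in $\Sigma^n(H,\Z)$.

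For nilpotent quotients, Klinge \cite{Klinge} characterized the finite generation of $K$ by a new invariant whose elements are partial orders. Church, Ershov and Putman \cite{CEP} for Torelli groups, and Kuckuck \cite{Kuckuck} for fibre products, descend a central series with the Bieri-Renz theorem, using the special structure of their groups at each step. We show that the ordinary invariants of $H$ always suffice.

A character $\chi$ of a normal subgroup $K$ of $H$ is \emph{$H$-invariant} if $\chi(hkh^{-1})=\chi(k)$ for all $h\in H$ and $k\in K$. Our first main result is the following.

\begin{theorem}\label{nil}
Let $H$ be a group of type $FP_n$ (resp.\ $F_n$) and let $K$ be a normal subgroup such that $H/K$ is nilpotent or, more generally, finite-by-nilpotent.

{\rm (a)} $K$ has type $FP_n$ (resp.\ $F_n$) if and only if $S(H,K)\subseteq\Sigma^n(H,\Z)$ (resp.\ $S(H,K)\subseteq\Sigma^n(H)$).

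{\rm (b)} Suppose that $K$ has type $FP_n$ (resp.\ $F_n$) and let $\chi$ be an $H$-invariant character of $K$. Then $[\chi]\in\Sigma^n(K,\Z)$ (resp.\ $\Sigma^n(K)$) if and only if $[\mu]\in\Sigma^n(H,\Z)$ (resp.\ $\Sigma^n(H)$) for all characters $\mu$ of $H$ with $\mu|_K=\chi$.
\end{theorem}

Part (b) contains \cite[Thm.~1.1]{KM}. It also covers invariant characters that have no extension, and it says that these always lie in the $\Sigma$-invariant of $K$. This is what makes (a) true. Invariance of $\chi$ cannot be dropped (Remark \ref{examples}), but for an arbitrary $\chi$ one can replace $H$ by the stabilizer of $\chi$.

\begin{corollary}\label{lcs}
Let $H$ have type $FP_n$ (resp.\ $F_n$). A normal subgroup $K$ with $H/K$ nilpotent has type $FP_n$ (resp.\ $F_n$) if and only if $K[H,H]$ does. In particular, if $[H,H]$ has type $FP_n$ (resp.\ $F_n$), then so does every subgroup that contains a term $\gamma_k(H)$ of the lower central series.
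\end{corollary}

Let $\mathcal I_g^b$ be the Torelli group of a surface of genus $g$ with $b\in\{0,1\}$ boundary components, and let $IA_m$ be the Torelli subgroup of the automorphism group of a free group of rank $m$. Extending work of Ershov and He \cite{EH}, Church, Ershov and Putman \cite{CEP} proved for $k\geq3$ that $\gamma_k(\mathcal I^b_g)$ is finitely generated when $g\geq 2k-1$, and $\gamma_k(IA_m)$ when $m\geq 4k-3$. For the $k$th term of the Johnson filtration of $IA_m$ their range is $m\geq 2k+3$; see also the survey \cite{Kuno}. We remove the dependence on $k$.

\begin{corollary}\label{torelli}
Let $H=\mathcal I_g^b$ with $g\geq4$, or $H=IA_m$ with $m\geq4$. For every $k$, all subgroups of $H$ containing $\gamma_k(H)$ are finitely generated. In particular, every term of the Johnson filtration is finitely generated.
\end{corollary}

Our second main result determines all quotients for which (b) is true. Call a function $f:Q\to\R$ on a group $Q$ \emph{Lipschitz} if $\sup_x|f(xs)-f(x)|<\infty$ for each $s\in Q$. Call it \emph{ascending} if there is a finite set $F\subseteq Q$ with
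$$\max_{s\in F}f(xs)\geq f(x)+1\quad\text{for all }x\in Q.$$
A finitely generated group $Q$ satisfies the \emph{maximum principle} if for every Lipschitz function $f$ there is a homomorphism $\psi:Q\to\R$, possibly zero, such that $f-\psi$ is not ascending.

\begin{theorem}\label{main}
For a finitely generated group $Q$ the following are equivalent.

{\rm (i)} $Q$ satisfies the maximum principle.

{\rm (ii)} The conclusion of Theorem \ref{nil}(b) holds for all $n$, all groups $K\trianglelefteq H$ of type $FP_n$ (resp.\ $F_n$) with $H/K\simeq Q$, and all $H$-invariant characters of $K$.

{\rm (iii)} That conclusion holds for $n=1$, all finitely generated $K$, all $H=K\rtimes Q$, and all $H$-invariant characters $K\to\Z$.
\end{theorem}

The maximum principle is a max-plus analogue of the fixed ray property of Conze and Guivarc'h \cite{CG}; see also \cite{Monod}. For many groups it reduces to the finite-dimensional part of Shalom's property $H_T$ \cite{Shalom}.

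\begin{theorem}\label{linear}
A finitely generated virtually nilpotent-by-abelian group $Q$ satisfies the maximum principle if and only if $H^1(Q,V)=0$ for every non-trivial irreducible finite-dimensional orthogonal representation $V$. A finitely generated linear group satisfies it if and only if it is virtually solvable and has this vanishing property.
\end{theorem}

For instance, (b) holds for $Q=\Z^d\rtimes_T\Z$ exactly when $T$ has no eigenvalue of modulus one other than $1$. It holds for $BS(1,m)$ with $m\geq2$ and for $(\Z/2)\wr\Z^d$. It fails for the infinite dihedral group, for $\Z\wr\Z$ and for all non-amenable groups. Part (a) is more restrictive.

\begin{theorem}\label{sharp}
Let $Q$ be finitely generated and either linear or virtually solvable. The conclusion of Theorem \ref{nil}(a) holds for $n=1$ and all finitely generated $H$ with $H/K\simeq Q$ if and only if $Q$ is finite-by-nilpotent.
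\end{theorem}

We do not know whether Theorem \ref{sharp} is true for all finitely generated $Q$. Our proof shows that a counterexample would be amenable.

Sections \ref{presigma} and \ref{premax} collect preliminaries, and Section \ref{seclinear} proves Theorem \ref{linear}. In Section \ref{secapp} we deduce Theorem \ref{nil} and its corollaries from Theorem \ref{main}. Section \ref{secfail} contains the counterexamples needed for Theorems \ref{main} and \ref{sharp}. The implication (i)$\Rightarrow$(ii) is proved in Sections \ref{sechom} and \ref{sectop}, which use only the preliminaries.

\section{Preliminaries on the $\Sigma$-invariants}\label{presigma}

Throughout, $n\geq1$, groups are countable, and $G'=[G,G]$. A \emph{character} of $G$ is a non-zero homomorphism $\chi:G\to\R$, and $S(G)$ is the set of classes $[\chi]$ modulo positive scalars. Put $G_\chi=\chi^{-1}[0,\infty)$. For $G$ of type $FP_n$, the set $\Sigma^n(G,\Z)$ consists of those $[\chi]$ for which $\Z$ has type $FP_n$ over $\Z G_\chi$. For $G$ of type $F_n$, we write $\Sigma^n(G)$ for the homotopical invariant of \cite{Renz}. Both invariants decrease with $n$ and equal $S(G)$ in dimension $0$. In dimension $1$ they agree, and they contain $[\chi]$ exactly when $G_\chi$ spans a connected subgraph of a locally finite Cayley graph.

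\begin{theorem}[\cite{BNS,BR,Renz}]\label{BR}
Let $G$ have type $FP_n$ (resp.\ $F_n$) and let $G'\subseteq N\subseteq G$. Then $N$ has type $FP_n$ (resp.\ $F_n$) if and only if $S(G,N)\subseteq\Sigma^n(G,\Z)$ (resp.\ $\Sigma^n(G)$).
\end{theorem}

A \emph{valuation} for $\chi$ on a $\Z G$-module $W$ is a map $w:W\to\R\cup\{\infty\}$ with $w(0)=\infty$, $w(a\pm b)\geq\min\{w(a),w(b)\}$ and $w(ga)=\chi(g)+w(a)$. A free module with a basis has the \emph{standard} valuation
$$v\Big(\sum z_{g,x}\,gx\Big)=\min\{\chi(g)\mid z_{g,x}\neq0\}.$$
A \emph{height function} for $\chi$ on a $G$-CW complex is a continuous real function with $v(gx)=\chi(g)+v(x)$. One exists whenever the action is free.

In either setting, the \emph{shift} $\sh(\varphi)$ of a map $\varphi$ is the supremum of the $t$ such that $w(\varphi(x))\geq v(x)+t$ for all $x$, where $v$ and $w$ belong to the source and the target. Shifts are superadditive under composition. An equivariant map has shift $>-\infty$ if its source is a finitely generated free module with the standard valuation, or a cocompact complex. We write $X^{(n)}$ for the $n$-skeleton of a chain complex or of a CW complex.

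\begin{theorem}[$\Sigma$-criterion; \cite{BR,Renz}, see also \cite{BG}]\label{crit}
{\rm (1)} Let $X\to\Z$ be a free $\Z G$-resolution with $X^{(n)}$ finitely generated, equipped with a standard valuation for $\chi$. Then $[\chi]\in\Sigma^n(G,\Z)$ if and only if some $\Z G$-chain endomorphism of $X^{(n)}$ lifting $\mathrm{id}_\Z$ has positive shift.

{\rm (2)} Let $X$ be a contractible free $G$-CW complex with $X^{(n)}$ cocompact, equipped with a height function for $\chi$. Then $[\chi]\in\Sigma^n(G)$ if and only if some $G$-map $X^{(n)}\to X^{(n)}$ has positive shift.
\end{theorem}

Powers of such a map have arbitrarily large shift. A change of resolution or basis, or a cellular approximation, costs only a bounded amount of shift. So these choices do not matter, and the map in (2) can be taken cellular. For $n=0$ the maps always exist.

\begin{lemma}\label{semi}
Let $G$ be finitely generated, let $M=\Z G\,m_0$ be a cyclic module, and let $\mu$ be a character of $G$ that is non-zero on the centre. Extend $\mu$ to $M\rtimes G$ by $\mu(M)=0$. Then $[\mu]\in\Sigma^1(M\rtimes G)$ if and only if $M=\Z G_\mu\,m_0$.
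\end{lemma}

\begin{proof}
Choose finitely many generators of $G$, including a central $z$ with $\mu(z)>0$. Then $G_\mu$ spans a connected subgraph, since any path can be translated upwards by a power of $z$. Add the generator $m_0$, whose edges join $(m,g)$ to $(m+gm_0,g)$. In the subgraph spanned by $M\times G_\mu$, the component of the identity has vertex set $\Z G_\mu m_0\times G_\mu$.
\end{proof}

\section{Preliminaries on the maximum principle}\label{premax}

Replacing $F$ by a product $F\cdots F$ shows that the constant $1$ in the definition of an ascending function can be replaced by any positive number. In particular, adding a bounded function does not affect the property.

\begin{lemma}\label{limit}
If $f:Q\to\R$ is Lipschitz and not ascending, then there are $x_j\in Q$ such that, for each $y\in Q$, the sequence $f(x_jy)-f(x_j)$ converges to a non-positive number.
\end{lemma}

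\begin{proof}
Exhaust $Q$ by finite sets $F_j$ and choose $x_j$ with $f(x_jy)-f(x_j)<1/j$ for all $y\in F_j$. The sequences are bounded, so we may pass to a diagonal subsequence.
\end{proof}

The next lemma is the usual averaging argument for amenable groups.

\begin{lemma}\label{average}
Let $H/K$ be amenable and let $\chi:K\to\R$ be an $H$-invariant homomorphism. If some Lipschitz function $\sigma$ on $H$ satisfies $\sigma(kh)=\chi(k)+\sigma(h)$ for all $k\in K$ and $h\in H$, then $\chi$ extends to a homomorphism $H\to\R$.
\end{lemma}

\begin{proof}
The function $x\mapsto\sigma(xh)-\sigma(x)$ is bounded and factors through $H/K$. Let $\mu(h)$ be its value under a right invariant mean. Right invariance makes $\mu$ additive. For $h\in K$ the function is constant with value $\chi(h)$.
\end{proof}

\begin{lemma}\label{amenable}
A group that satisfies the maximum principle is amenable.
\end{lemma}

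\begin{proof}
Let $Q$ be non-amenable with finite symmetric generating set $S$, and put $\Pi u(x)=|S|^{-1}\sum_{s\in S}u(xs)$. By Kesten's theorem \cite{Kesten}, the norm of $\Pi$ on $\ell^2(Q)$ is smaller than some $\theta<1$. The function $u=\sum_{j\geq0}\theta^{-j}\Pi^j\delta_1$ is positive and satisfies $\Pi u\leq\theta u$. Hence $u(xs)\leq|S|u(x)$ for $s\in S$, and $f=-\log u$ is Lipschitz. Jensen's inequality gives $\Pi f\geq f-\log\theta$. Every homomorphism $\psi$ satisfies $\Pi\psi=\psi$, so $f-\psi$ is ascending.
\end{proof}

\begin{lemma}\label{extension}
Let $N$ be a normal subgroup of a finitely generated group $Q$. Suppose that $Q/N$ and all finitely generated subgroups of $N$ satisfy the maximum principle. Suppose also that every homomorphism $N\to\R$ that is bounded on each $Q$-conjugacy class is $Q$-invariant. Then $Q$ satisfies the maximum principle.
\end{lemma}

\begin{proof}
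Let $f$ be Lipschitz. Let $\mathcal C$ be the smallest set of real functions on $Q$ that contains $f$ and is closed under left translation, addition of constants, maxima of pairs and pointwise limits. These operations preserve the Lipschitz bounds of $f$, so $\mathcal C_0=\{g\in\mathcal C\mid g(1)=0\}$ is compact. For fixed $\psi$ and $F$ they also preserve the condition that $g-\psi$ is ascending with respect to $F$. It therefore suffices to find $g\in\mathcal C$ and $\psi$ such that $g-\psi$ is not ascending.

Let $N_0\subseteq N$ be a finitely generated subgroup. Apply the maximum principle to $f|_{N_0}$. By Lemma \ref{limit} and compactness we obtain $g\in\mathcal C_0$ and a homomorphism $\lambda:N_0\to\R$ with $g\leq\lambda$ on $N_0$. The function
$$\tilde g(x)=\sup_{a\in N_0}\big(g(ax)-\lambda(a)\big)$$
is finite because $g$ is Lipschitz. It lies in $\mathcal C_0$, and $\tilde g(ax)=\lambda(a)+\tilde g(x)=\tilde g(a)+\tilde g(x)$ for $a\in N_0$.

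Letting $N_0$ grow and using compactness, we find $g\in\mathcal C_0$ with $g(ax)=g(a)+g(x)$ for all $a\in N$ and $x\in Q$. The homomorphism $g|_N$ is bounded on conjugacy classes, since $g(xax^{-1})=g(xa)-g(x)$. So it is $Q$-invariant. By Lemmas \ref{amenable} and \ref{average} it extends to a homomorphism $\psi_0$ on $Q$. Now $g-\psi_0$ is a Lipschitz function on $Q/N$. For a suitable homomorphism $\psi_1$ on $Q/N$, the function $g-\psi_0-\psi_1$ is not ascending.
\end{proof}

\begin{corollary}\label{nilmax}
Finitely generated (locally finite)-by-nilpotent groups satisfy the maximum principle.
\end{corollary}

\begin{proof}
For abelian $Q$, which includes no restriction on torsion, we use a penalty function as in Omori's maximum principle \cite{Omori}. Write $\bar x$ for the image of $x$ in the Euclidean space $Q\otimes\R$. A Lipschitz function $f$ grows at most linearly, so $f(x)-\epsilon\|\bar x\|^2$ has a maximum at some point $x_\epsilon$. Then
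$$f(x_\epsilon s)-f(x_\epsilon)\leq\langle2\epsilon\bar x_\epsilon,\bar s\rangle+\epsilon\|\bar s\|^2\quad\text{for all }s\in Q.$$
Taking for $s$ the generators and their inverses shows that $2\epsilon\bar x_\epsilon$ stays bounded as $\epsilon\to0$. If $\xi$ is an accumulation point and $\psi(s)=\langle\xi,\bar s\rangle$, then $f-\psi$ is not ascending.

The nilpotent case follows by induction on the class, from Lemma \ref{extension} with $N$ the centre. Finite groups carry no ascending functions, and a locally finite group has no characters. So one more application of Lemma \ref{extension} finishes the proof.
\end{proof}

\section{The maximum principle for linear groups: proof of Theorem \ref{linear}}\label{seclinear}

The second assertion follows from the first and Lemma \ref{amenable}. Indeed, a finitely generated amenable linear group is virtually solvable \cite{Tits}, and hence virtually nilpotent-by-abelian by the Lie-Kolchin-Mal'cev theorem.

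\subsection{The vanishing is necessary}
Let $V$ be a non-trivial irreducible finite-dimensional orthogonal representation with $H^1(Q,V)\neq0$, and let $S$ be a finite symmetric generating set. The operator $\sum_{s\in S}(s-1)$ on $V$ is injective, hence surjective. After subtracting a coboundary we therefore have a non-zero cocycle $b$ with $\sum_{s\in S}b(s)=0$. The span of $b(Q)$ is invariant, so it equals $V$.

Fix a unit vector $\xi$ and put $f(x)=\langle b(x),\xi\rangle$. Since $f(xy)-f(x)=\langle b(y),x^{-1}\xi\rangle$, this function is Lipschitz. Suppose that $f-\psi$ is not ascending. Lemma \ref{limit} gives a unit vector $\eta$ such that $u(y)=\psi(y)-\langle b(y),\eta\rangle$ is non-negative. We have $u(1)=0$ and $\sum_{s\in S}u(ys)=|S|u(y)$, so $u=0$. Then
$$\langle b(y),x^{-1}\eta\rangle=\psi(xy)-\psi(x)=\langle b(y),\eta\rangle$$
for all $x$ and $y$. Thus $\eta$ is fixed by $Q$, a contradiction.

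\subsection{The vanishing is sufficient}
By hypothesis $H^1(Q,V)=0$ for every finite-dimensional orthogonal or unitary $V$ with $V^Q=0$. Choose a nilpotent normal subgroup $N$ such that $A=Q/N$ has a normal subgroup $A_0\simeq\Z^d$ of finite index.

For $V=(A_0\otimes\R)/(A_0\otimes\R)^A$, the group $\Hom(A_0,V)^A=H^1(A,V)$ embeds in $H^1(Q,V)=0$. So the projection $A_0\to V$ vanishes, that is, $A_0$ is central in $A$. By Lemma \ref{extension}, $A$ satisfies the maximum principle.

Let $V$ be a finite-dimensional unitary $A$-module with $V^A=0$. Non-trivial one-dimensional representations of $A_0$ have no cohomology, so
$$H^2(A,V)=\big(H^2(A_0,\C)\otimes V^{A_0}\big)^A=H^2(A_0,\C)\otimes V^A=0.$$
The five-term exact sequence now gives $\Hom(N,V)^A=0$. Dually:
\begin{equation}\label{star}
\text{$A$ acts trivially on each finite-dimensional unitarizable submodule of $\Hom(N,\C)$.}
\end{equation}

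Since $A$ is finitely presented, $M=N/N'\otimes\C$ is a finitely generated $\C A_0$-module. Let $I$ be its annihilator, regarded as an ideal of Laurent polynomials. Suppose that $I$ vanishes at a point $\omega\neq1$ of the torus of unitary characters of $A_0$, and let $\mathfrak m_\omega$ be the corresponding maximal ideal. Then $M/\mathfrak m_\omega M\neq0$ by Nakayama's lemma. Its dual is a finite-dimensional submodule of $\Hom(N,\C)$ on which $A_0$ acts by non-trivial unitary scalars. This contradicts (\ref{star}).

Now let $\lambda:N\to\R$ be a homomorphism that is bounded on conjugacy classes, and let $m\in N/N'$. The bounded function $a\mapsto\lambda(a\cdot m)$ on $A_0$ is the sequence of Fourier coefficients of a distribution on the torus. This distribution is annihilated by $I$, so its support is contained in $\{1\}$. Hence the function is a polynomial, and being bounded it is constant. Thus $\lambda$ has a finite $A$-orbit, and by (\ref{star}) it is invariant. Lemma \ref{extension} and Corollary \ref{nilmax} complete the proof. \qed

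\medskip
The proof shows that the maximum principle is also equivalent to the centrality of $A_0$ together with (\ref{star}). With Corollary \ref{nilmax} and Lemma \ref{amenable}, this gives the examples listed in the introduction.

\section{Applications of Theorem \ref{main} to nilpotent quotients: proof of Theorem \ref{nil} and its corollaries}\label{secapp}

We argue in the homological case; the homotopical case is identical.

\subsection{Proof of Theorem \ref{nil}}
Part (b) follows from Theorem \ref{main} and Corollary \ref{nilmax}.

For (a), suppose first that $K$ has type $FP_n$. Then so does $KH'$, because $KH'/K$ is virtually polycyclic. Theorem \ref{BR} gives $S(H,K)=S(H,KH')\subseteq\Sigma^n(H,\Z)$.

Conversely, assume this inclusion and put $K_i=K\gamma_i(H)$. We show by induction that $K_i$ has type $FP_n$, starting from $K_1=H$. Suppose that it does, and let $[\chi]\in S(K_i,K_{i+1})$. Since $[H,K_i]\subseteq K_{i+1}$, the character $\chi$ is $H$-invariant. Any extension of $\chi$ vanishes on $K$, so it lies in $\Sigma^n(H,\Z)$. By (b), $[\chi]\in\Sigma^n(K_i,\Z)$. Theorem \ref{BR} now shows that $K_{i+1}$ has type $FP_n$. For large $i$ the index of $K$ in $K_i$ is finite, so $K$ has type $FP_n$. \qed

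\subsection{Proof of Corollary \ref{lcs}}
The first claim follows from (a), since $S(H,K)=S(H,KH')$. Apply it to $K=\gamma_k(H)$ with $k\geq2$. A subgroup containing $\gamma_k(H)$ is an extension of $\gamma_k(H)$ by a finitely generated nilpotent group, so it too has type $FP_n$. \qed

\subsection{Proof of Corollary \ref{torelli}}
The groups $H$ and $H'$ are finitely generated, by \cite[Thm.~A]{CEP} for $\mathcal I_g^b$ and by \cite{EH} for $IA_m$. Apply Corollary \ref{lcs} with $n=1$, and recall that the $k$th term of the Johnson filtration contains $\gamma_k(H)$. \qed

\section{Extensions for which the criteria fail}\label{secfail}

\subsection{Proof of (iii)$\Rightarrow$(i) in Theorem \ref{main}}\label{construction}
The implication (ii)$\Rightarrow$(iii) is trivial. Suppose that (i) fails. Then there is a Lipschitz function $f$ on $Q$ such that $f+\psi$ is ascending for every homomorphism $\psi$. After rounding, $f$ takes integer values. For each $s\in Q$ the non-empty sets
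$$U(s,j)=\{x\in Q\mid f(xs)-f(x)=j\},\qquad j\in\Z,$$
form a finite partition of $Q$.

Let $V$ be the $\mathbb F_3$-vector space with basis $\{e_x\}_{x\in Q}$, and write its endomorphisms on the right. Let $\tau_s$ be the map $e_x\mapsto e_{xs}$. For $U\subseteq Q$ let $p_U$ be the coordinate projection onto the span of $\{e_x\}_{x\in U}$. Let $L$ be the group generated by the $\tau_s$ and the involutions $1+p_{U(s,j)}$, where $s$ runs over a finite symmetric generating set. Then $L$ is finitely generated. Let $R\subseteq\operatorname{End}(V)$ be the ring spanned by $L$.

The sets $U$ with $p_U\in R$ form a Boolean algebra that is closed under right translation. It contains all the sets $U(s,j)$, because
$$U(ss',j)=\bigcup_i\big(U(s,i)\cap U(s',j-i)s^{-1}\big).$$
So we can define
$$\rho(s)=\sum_jz^jp_{U(s,j)}\tau_s\in R[z^{\pm1}].$$
In the faithful action on $V[z^{\pm1}]$, this element sends $e_x$ to $z^{f(xs)-f(x)}e_{xs}$. Hence $\rho$ is a homomorphism from $Q$ to the group of units.

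Let $G=L\times\langle z\rangle\times Q$ act on $M=R[z^{\pm1}]$ by $(l,z^a,q)\cdot m=z^a\,l\,m\,\rho(q)^{-1}$, and put
$$K=M\rtimes(L\times\langle z\rangle),\qquad H=M\rtimes G=K\rtimes Q.$$
The element $1$ generates $M$ over $L\times\langle z\rangle$, so $K$ is finitely generated. Let $\chi:K\to\Z$ be the exponent of $z$, which is $H$-invariant. Since $R[z]\neq M$, Lemma \ref{semi} gives $[\chi]\notin\Sigma^1(K)$.

Let $\mu$ be an extension of $\chi$ and put $\psi=\mu|_Q$. Since $f+\psi$ is ascending, $Q$ is covered by finitely many sets $U(s_i,j_i)$ with $j_i+\psi(s_i)\geq1$. Shrink these to a partition by sets $U_i\subseteq U(s_i,j_i)$ with $p_{U_i}\in R$. Then $p_{U_i}\rho(s_i)=z^{j_i}p_{U_i}\tau_{s_i}$, and therefore
$$1=\sum_iz^{j_i}\,p_{U_i}\tau_{s_i}\,\rho(s_i)^{-1}=\zeta\cdot1$$
for some $\zeta\in\Z G$ supported where $\mu\geq1$. For $g\in G$ and large $k$ we obtain $g\cdot1=g\zeta^k\cdot1\in\Z G_\mu\cdot1$. By Lemma \ref{semi}, $[\mu]\in\Sigma^1(H)$. Thus (iii) fails. \qed

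\subsection{Proof of Theorem \ref{sharp}}
One direction is Theorem \ref{nil}(a). For the other, assume that the conclusion of (a) holds for $Q$ in dimension $1$. Taking $H=Q$ and using Theorem \ref{BR}, we see that $Q'$ is finitely generated.

\smallskip
{\bf Claim.} {\it Let $G$ be finitely generated. A $(G\times Q)$-module $M$ that is finitely generated over $G\times Q'$ is finitely generated over $G$.}
\smallskip

Indeed, put $H=M\rtimes(G\times Q)$ and $K=M\rtimes G$. Then $KH'$ is finitely generated, so $S(H,K)\subseteq\Sigma^1(H)$. By our assumption $K$ is finitely generated, which proves the claim.

We show next that $Q$ satisfies the maximum principle. Otherwise take the groups of Subsection \ref{construction}, and put $K_1=M\rtimes(L\times\langle z\rangle\times Q')$. Let $\chi_1$ be the exponent of $z$ on $K_1$. Its extensions to $H$ also extend $\chi$, so they lie in $\Sigma^1(H)$. As $H/K_1$ is abelian, Theorem \ref{nil}(b) gives $[\chi_1]\in\Sigma^1(K_1)$. By Lemma \ref{semi},
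$$M=\sum_{q\in Q'}R[z]\rho(q).$$
Hence $M[(1+z)^{-1}]$ is cyclic over $L\times\langle1+z\rangle\times Q'$. It is not finitely generated over $L\times\langle1+z\rangle$, because its elements have poles of unbounded order at $z=0$. This contradicts the claim. So $Q$ is amenable, and by \cite{Tits} it is virtually solvable in both cases of the theorem.

The claim for $G=1$ and $M=\Z[Q/U]$ shows:
\begin{equation}\label{supp}
\text{a subgroup $U$ has finite index in $Q$ whenever $UQ'$ does.}
\end{equation}
From now on we use only (\ref{supp}) and the finite generation of $Q'$. Both pass to quotients. We induct on the derived length of a solvable normal subgroup of finite index. By induction, $Q$ has an abelian normal subgroup with finite-by-nilpotent quotient. Since $\Sigma^1(Q)=S(Q)$, this subgroup is finitely generated by Theorem \ref{nil}(a). Thus $Q$ is virtually polycyclic.

Suppose that $Q$ is not finite-by-nilpotent. After passing to a quotient, we may assume that all its proper quotients are. Choose a non-trivial free abelian normal subgroup $A$ of minimal rank, so that $V=A\otimes\mathbb Q$ is irreducible. By theorems of Baer and Hall \cite[Section~14.5]{Rob2}, a finitely generated group is finite-by-nilpotent exactly when some term of its upper central series has finite index. Hence $A$ is not central, and $A\cap Q'$ has finite index in $A$.

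A nilpotent group has no cohomology with coefficients in a non-trivial irreducible finite-dimensional rational module \cite{Rob1}. The same follows for a finite-by-nilpotent group, by taking invariants under the finite normal subgroup. So $H^2(Q/A,V)=0$, and the inclusion $A\to V$ extends to a cocycle $b:Q\to V$. The subgroup $U=b^{-1}(0)$ meets $A$ trivially, so it has infinite index. Since $Q$ is finitely generated, $b(Q)\subseteq\frac1mA$ for some $m$. Therefore $AU$ has finite index, and so does $Q'U$. This contradicts (\ref{supp}). \qed

\begin{remark}\label{examples}
Without invariance, the $\Sigma$-invariants of $H$ say nothing about $\chi$. Let $K$ be either $\Z^2$ or free of rank $2$, and let $H=K\rtimes\Z$, where $\Z$ acts on $K/K'$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. In both cases $H'=K$, we have $\Sigma^n(H)=S(H)$, and no character of $K$ extends to $H$. But $\Sigma^n(K)$ is the whole circle in the first case and is empty in the second.
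\end{remark}

\section{The proof of the homological part of Theorem \ref{main}}\label{sechom}

It remains to prove (i)$\Rightarrow$(ii). Let $K\trianglelefteq H$ be groups of type $FP_n$, put $Q=H/K$, and let $\chi$ be an $H$-invariant character of $K$. Fix a free $\Z K$-resolution $(X,\partial)$ of $\Z$ with $X^{(n)}$ finitely generated, and a standard valuation $v$ for $\chi$. The maximum principle is not used until Subsection \ref{end}.

\subsection{A Lipschitz function attached to $\chi$}
For $h\in H$, an \emph{$h$-map} is an additive chain map $\varphi:X^{(n)}\to X^{(n)}$ that lifts $\mathrm{id}_\Z$ and satisfies $\varphi(kx)=hkh^{-1}\varphi(x)$ for $k\in K$. Such maps exist by the comparison theorem. Their shift is $>-\infty$ because $\chi$ is invariant. Define
$$\sigma(h)=\sup\{\sh(\varphi)\mid\varphi\text{ is an $h$-map}\}.$$

\begin{lemma}\label{sigma}
If $[\chi]\notin\Sigma^n(K,\Z)$, then $\sigma$ is real-valued and Lipschitz, and $\sigma(kh)=\chi(k)+\sigma(h)$ for all $k\in K$ and $h\in H$.
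\end{lemma}

\begin{proof}
Composition of maps gives $\sigma(hh')\geq\sigma(h)+\sigma(h')$, and Theorem \ref{crit} gives $\sigma(1)\leq0$. Hence $\sigma(h)\leq-\sigma(h^{-1})<\infty$, and
$$\sigma(s)\leq\sigma(hs)-\sigma(h)\leq-\sigma(s^{-1}).$$
Finally, $\varphi\mapsto k\varphi$ is a bijection from $h$-maps to $kh$-maps that adds $\chi(k)$ to the shift.
\end{proof}

\subsection{Extending maps with bounded loss}
In this subsection we assume that $[\chi]\in\Sigma^{n-1}(K,\Z)$, which is automatic for $n=1$. We denote by $(W,d)$ any $\Z K$-resolution of $\Z$ with a valuation $w$ for $\chi$. We put $\partial=0$ on $X_0$, while $d$ on $W_0$ means the augmentation.

\begin{lemma}\label{fill}
There is a constant $\lambda\geq0$, independent of $W$, with the following property. Let $1\leq p\leq n$, and let $g:X^{(n-p+1)}\to W$ be $K$-linear of degree $p-1$ with $dg=-g\partial$ and $\sh(g)\geq t\in\R$. Then there is a $K$-linear map $\hat g:X^{(n-p)}\to W$ of degree $p$ with $d\hat g=g+\hat g\partial$ and $\sh(\hat g)\geq t-\lambda$.
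\end{lemma}

\begin{proof}
By Theorem \ref{crit} there is a $K$-chain endomorphism $P$ of $X^{(n-1)}$ that lifts $\mathrm{id}_\Z$ and has $\sh(P)\geq1$. Choose a $K$-linear $\Delta:X^{(n-1)}\to X^{(n)}$ with $\partial\Delta+\Delta\partial=1-P$, and choose $\lambda\geq0$ with $\sh(\Delta)\geq-\lambda$. The maps $\Delta_N=\Delta(1+P+\dots+P^{N-1})$ satisfy
$$\partial\Delta_N+\Delta_N\partial=1-P^N,\qquad\sh(\Delta_N)\geq-\lambda.$$

Since $W$ is exact, we can construct degree by degree a $K$-linear $g_0$ with $dg_0=g+g_0\partial$. Choose $N$ with $N+\sh(g_0)\geq t$, and put $\hat g=g_0P^N-g\Delta_N$. Then $\sh(\hat g)\geq t-\lambda$, and
$$d\hat g=gP^N+g_0P^N\partial+g\partial\Delta_N=g+(g_0P^N-g\Delta_N)\partial.\qedhere$$
\end{proof}

As $K$ and $H$ have type $FP_n$, so does $Q$ \cite[Section~2]{Bieri}. Choose a free $\Z Q$-resolution of $\Z$ with bases $E_p$ such that $E_0=\{e_0\}$ and $E_p$ is finite for $p\leq n$. Wall's construction \cite{Wall2} gives a free $\Z H$-resolution of $\Z$ of the form
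$$Y=\bigoplus_{p\geq0}\ \bigoplus_{e\in E_p}\Z H\otimes_{\Z K}(e\otimes X),\qquad d(e\otimes x)=e\otimes\partial x+\alpha_e(x).$$
Here $e\otimes X_q$ is a copy of $X_q$ placed in degree $p+q$. The map $\alpha_e$ is $K$-linear and takes values in the summands indexed by $E_0,\dots,E_{p-1}$. From $d^2=0$ we get $d\alpha_e=-\alpha_e\partial$. We identify $X$ with $e_0\otimes X$.

For $h\in H$ and $e\in E_p$ with $p\leq n$, call $B(h,e)=h(e\otimes X^{(n-p)})$ a \emph{block of dimension $p$}. It is a $K$-submodule that depends only on $e$ and $hK$, and $Y^{(n)}$ is the direct sum of the blocks.

Let $\mu$ be an extension of $\chi$ to $H$, and let $u$ be the standard valuation for $\mu$ on $Y$. Then $u(h(e\otimes x))=\mu(h)+v(x)$, and the value of $u$ on a chain is its minimum on the block components. We regard functions on $Q$ as functions on $H$.

\begin{lemma}\label{glue}
Let $\beta:Q\to\R$ be Lipschitz. Let $r$ be a $K$-chain map lifting $\mathrm{id}_\Z$ from the sum of the blocks of dimension $0$ to $W$, such that $w(r(y))\geq u(y)+\beta(h)$ for $y\in B(h,e_0)$. Then $r$ extends to a $K$-chain map $Y^{(n)}\to W$ with
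\begin{equation}\label{bound}
w(r(y))\geq u(y)+\beta(h)-\Lambda\quad\text{for all }y\in B(h,e).
\end{equation}
The constant $\Lambda$ does not depend on $r$ and is unchanged when a constant is added to $\beta$. If $(W,w)=(Y,u)$, $\beta$ is constant and $r$ is $H$-equivariant, then the extension can be chosen $H$-equivariant.
\end{lemma}

\begin{proof}
There is a finite set $F_0\subseteq H$ such that, for $e\in E_p$ and $1\leq p\leq n$, the image $\alpha_e(X^{(n-p+1)})$ lies in the sum of the blocks $B(s,e')$ of dimension less than $p$ with $s\in F_0$. Choose $C$ such that these restrictions of the $\alpha_e$ have shift at least $-C$, and such that $|\beta(hs)-\beta(h)|\leq C$ for all $h\in H$ and $s\in F_0$.

Suppose that $r$ is defined on the blocks of dimension less than $p$ and satisfies (\ref{bound}) with a constant $\Lambda_{p-1}$, where $\Lambda_0=0$. For $e\in E_p$ and $h$ in a transversal of $K$, put $g(x)=r(h\alpha_e(x))$. Then $dg=-g\partial$ and
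$$\sh(g)\geq\mu(h)+\beta(h)-\Lambda_{p-1}-2C.$$
The map $g$ is $K$-linear for the twisted action $k*y=hkh^{-1}y$ on $W$. Since $\chi$ is invariant, $w$ is still a valuation for $\chi$ under this action. Take $\hat g$ from Lemma \ref{fill} and put $r(h(e\otimes x))=\hat g(x)$. This extends $r$ as a $K$-chain map, and (\ref{bound}) holds with $\Lambda_p=\Lambda_{p-1}+2C+\lambda$. For the last assertion, make the choice only for $h=1$ and extend equivariantly.
\end{proof}

\subsection{Proof of the homological part of Theorem \ref{main}}\label{end}
The next proposition is a case of a result on subnormal subgroups in \cite{KM}. We give a proof that also works homotopically.

\begin{prop}\label{easy}
If $[\chi]\in\Sigma^n(K,\Z)$, then $[\mu]\in\Sigma^n(H,\Z)$ for each extension $\mu$ of $\chi$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the constant of Lemma \ref{glue} for $(W,w)=(Y,u)$ and constant $\beta$. By Theorem \ref{crit} there is a $1$-map $\varphi$ with $\sh(\varphi)\geq\Lambda+1$. Apply the lemma to $r(hx)=h\varphi(x)$ and $\beta=\Lambda+1$. The result is an $H$-equivariant endomorphism of $Y^{(n)}$ with shift at least $1$. Now use Theorem \ref{crit} again.
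\end{proof}

\begin{prop}\label{key}
Suppose that $[\chi]\in\Sigma^{n-1}(K,\Z)\setminus\Sigma^n(K,\Z)$. If $\mu$ extends $\chi$ and $[\mu]\in\Sigma^n(H,\Z)$, then $\mu-\sigma$ is an ascending function on $Q$.
\end{prop}

\begin{proof}
By Lemma \ref{sigma}, $\beta=\sigma-\mu-1$ is a Lipschitz function on $Q$. For each $h$ in a transversal choose an $h$-map $\varphi_h$ with $\sh(\varphi_h)\geq\sigma(h)-1$. Define $r(hx)=\varphi_h(x)$ for $x\in X^{(n)}$. This map is $K$-equivariant, and
$$v(r(hx))\geq v(x)+\sigma(h)-1=u(hx)+\beta(h).$$
Lemma \ref{glue} extends it to a map $r:Y^{(n)}\to X^{(n)}$ satisfying (\ref{bound}).

By Theorem \ref{crit} there is an $H$-equivariant endomorphism $\Phi$ of $Y^{(n)}$, lifting $\mathrm{id}_\Z$, with $\sh(\Phi)\geq\Lambda+2$. Since $X^{(n)}$ is finitely generated over $K$, there is a finite set $F\subseteq H$ such that $\Phi(X^{(n)})$ involves only blocks $B(s,e)$ with $s\in F$.

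For any $h\in H$, the map $x\mapsto r(h\Phi(x))$ is an $h$-map. By (\ref{bound}),
\begin{align*}
v\big(r(h\Phi(x))\big)&\geq u(h\Phi(x))+\min_{s\in F}\beta(hs)-\Lambda\\
&\geq v(x)+\mu(h)+1+\min_{s\in F}(\sigma-\mu)(hs).
\end{align*}
The definition of $\sigma$ now gives $(\sigma-\mu)(h)\geq1+\min_{s\in F}(\sigma-\mu)(hs)$, as required.
\end{proof}

Assume finally that $Q$ satisfies the maximum principle. In view of Proposition \ref{easy}, we must show that if $[\chi]\notin\Sigma^n(K,\Z)$, then some extension lies outside $\Sigma^n(H,\Z)$. Since the invariants decrease with $n$, we may lower $n$ and assume that $[\chi]\in\Sigma^{n-1}(K,\Z)$.

By Lemmas \ref{amenable}, \ref{average} and \ref{sigma}, $\chi$ has an extension $\mu_0$, and $\mu_0-\sigma$ is a Lipschitz function on $Q$. Choose a homomorphism $\psi$ on $Q$ such that $\mu_0-\sigma-\psi$ is not ascending. Then $\mu=\mu_0-\psi$ extends $\chi$, and Proposition \ref{key} gives $[\mu]\notin\Sigma^n(H,\Z)$. \qed

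\section{Cellular maps and the homotopical part of Theorem \ref{main}}\label{sectop}

Now let $K$ and $H$ have type $F_n$. Let $X$ be a contractible free $K$-CW complex with cocompact $n$-skeleton, and let $v$ be a height function for $\chi$. An \emph{$h$-map} is now a continuous map $\varphi:X^{(n)}\to X^{(n)}$ with $\varphi(kx)=hkh^{-1}\varphi(x)$. Such maps exist because $X^{(n)}$ is $(n-1)$-connected. Define $\sigma$ as before. Lemma \ref{sigma} holds with the same proof, using Theorem \ref{crit}(2). We need topological forms of Lemmas \ref{fill} and \ref{glue}.

\subsection{Extending maps with bounded loss}
Assume that $[\chi]\in\Sigma^{n-1}(K)$. Let $W$ be any $(n-1)$-connected $K$-CW complex with a height function $w$ for $\chi$. On a product with $X$, the group $K$ acts through $X$ and the height is that of the $X$-coordinate.

\begin{lemma}\label{filltop}
There is a constant $\lambda\geq0$, independent of $W$, with the following property. Let $1\leq p\leq n$, and let $g:S^{p-1}\times X^{(n-p+1)}\to W$ be a $K$-map with $\sh(g)\geq t$. Then the restriction of $g$ to $S^{p-1}\times X^{(n-p)}$ extends to a $K$-map $\hat g:D^p\times X^{(n-p)}\to W$ with $\sh(\hat g)\geq t-\lambda$.
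\end{lemma}

\begin{proof}
Choose a cellular $K$-map $P:X^{(n-1)}\to X^{(n-1)}$ with $\sh(P)\geq1$. Choose a cellular $K$-homotopy $\Delta:X^{(n-1)}\times[0,1]\to X^{(n)}$ from the inclusion to $P$, and $\lambda\geq0$ with $\sh(\Delta)\geq-\lambda$. Prolong $\Delta$ to all times $\tau\geq0$ by
$$\Delta(x,j+\tau)=\Delta(P^jx,\tau)\qquad(j\in\mathbb N,\ 0\leq\tau\leq1).$$
The prolonged map still has shift at least $-\lambda$, and it sends $X^{(q)}\times[0,\infty)$ into $X^{(q+1)}$.

Since $W$ is $(n-1)$-connected, the restriction of $g$ has some equivariant extension $g_0$ to $D^p\times X^{(n-p)}$. Choose $N\geq1$ with $N+\sh(g_0)\geq t$. View $D^p$ as a smaller disc together with a collar $S^{p-1}\times[0,N]$, where $S^{p-1}\times\{0\}$ is the outer boundary. Put
$$\hat g(b,x)=g_0(b,P^Nx)\ \text{ on the smaller disc},\qquad\hat g((b,\tau),x)=g(b,\Delta(x,\tau))\ \text{ on the collar}.$$
The two formulas agree at $\tau=N$. The first has shift at least $t$, and the second has shift at least $t-\lambda$.
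\end{proof}

The group $Q$ has type $F_n$ \cite[Section~7.2]{Geo}. Choose a $K(Q,1)$ with one vertex $e_0$ and finite $n$-skeleton, and let $E_p$ be its set of $p$-cells. The Borel construction and the Rebuilding Lemma \cite[Sections~6.1 and~7.1]{Geo} give a contractible free $H$-CW complex $Y$ built as follows. One starts with $H\times_KX$. Then, for $p=1,2,\dots$ and each $e\in E_p$, one attaches a copy of $H\times_K(D^p\times X)$ along a cellular $K$-map $\alpha_e$ from $S^{p-1}\times X$ to the previous stage.

Write $e(b,x)$ for the image in $Y$ of $(b,x)\in D^p\times X$. The skeleton $Y^{(n)}$ is cocompact, and it is the union of the $K$-invariant blocks
$$B(h,e)=h\,e(D^p\times X^{(n-p)}).$$
Given an extension $\mu$ of $\chi$, choose a height function $u$ for $\mu$ on $Y$ that restricts to $v$ on $X$.

\begin{lemma}\label{gluetop}
Lemma \ref{glue} holds with continuous $K$-maps in place of chain maps, unions of blocks in place of sums, and $W=Y^{(n)}$ in its last assertion.
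\end{lemma}

\begin{proof}
By cocompactness there is a finite set $F_0\subseteq H$ such that, for $e\in E_p$ and $1\leq p\leq n$, the image $\alpha_e(S^{p-1}\times X^{(n-p+1)})$ lies in the blocks $B(s,e')$ of dimension less than $p$ with $s\in F_0$. There is also a constant $C$ that bounds
\begin{itemize}
\item $|u(\alpha_e(b,x))-v(x)|$ on $S^{p-1}\times X^{(n-p+1)}$,
\item $|u(e(b,x))-v(x)|$ on $D^p\times X^{(n-p)}$,
\item $|\beta(hs)-\beta(h)|$ for $h\in H$ and $s\in F_0$.
\end{itemize}

In the inductive step put $g(b,x)=r(h\alpha_e(b,x))$. This map is equivariant for the action on $W$ twisted by $h$, and its shift is at least $\mu(h)+\beta(h)-\Lambda_{p-1}-2C$. Take $\hat g$ from Lemma \ref{filltop} and put $r(h\,e(b,x))=\hat g(b,x)$. On $S^{p-1}\times X^{(n-p)}$ this agrees with the map already defined. The bound (\ref{bound}) holds with $\Lambda_p=\Lambda_{p-1}+3C+\lambda$. In the $H$-equivariant case we again choose $\hat g$ only for $h=1$.
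\end{proof}

\subsection{Proof of the homotopical part of Theorem \ref{main}}
The proofs of Propositions \ref{easy} and \ref{key} use only Theorem \ref{crit}, Lemmas \ref{sigma} and \ref{glue}, and the existence of a finite set $F$ such that $\Phi(X^{(n)})$ lies in the blocks $B(s,e)$ with $s\in F$. Here $F$ exists because $X^{(n)}$ is cocompact and the blocks are $K$-invariant. So Lemma \ref{gluetop}, applied with $W=Y^{(n)}$ and with $W=X^{(n)}$, gives both propositions for the homotopical invariants.

If now $[\chi]\in\Sigma^{n-1}(K)\setminus\Sigma^n(K)$ and $Q$ satisfies the maximum principle, then the character $\mu=\mu_0-\psi$ constructed at the end of Section \ref{sechom} extends $\chi$ and lies outside $\Sigma^n(H)$. As before, the general case follows by lowering $n$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
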